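\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue]{hyperref}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\tD}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
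\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Gaussian value distribution of Hecke eigenfunctions]{Gaussian value distribution of Hecke eigenfunctions over totally real fields of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
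Let $F$ be a totally real field of degree $d$, and let $\cF(\Omega,\fq)$ be the family of Hecke--Maass forms of prime level $\fq$ and varying nebentypus, with Laplace eigenvalues in a box $\Omega$, on a compact quaternionic quotient of $\bH^d$. As $N(\fq)\to\infty$, we show that the value distribution of a form in $\cF(\Omega,\fq)$ is on average within $2/\sqrt d$ of the Gaussian in total variation. We obtain the same saving for the joint distribution at finitely many nearby points. Thus Berry's random wave prediction holds in the level aspect for almost all forms as the degree tends to infinity. The proof is unconditional. It combines Stein's method with a fourth moment bound that has the exact Gaussian constant.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Background}
Berry \cite{Berry} predicted that Laplace eigenfunctions of a chaotic system look locally like Gaussian random waves. Hejhal and Rackner \cite{HR} tested this numerically for Maass forms, and conjectured that the value of a normalized eigenfunction at a random point tends in law to the normal distribution as the eigenvalue grows. Ab\'ert, Bergeron and Le Masson \cite{ABL} formulated the prediction in the \textit{level aspect}, where the eigenvalue stays bounded and the volume grows. For newforms, and for the value at a single point, it takes the following shape.

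\begin{conj}[Gaussian Distribution Conjecture]\label{conj}
Let $Y_n$ be compact congruence quotients of a symmetric space of non-compact type, with $\vol(Y_n)\to\infty$. Let $u_n$ be a real Hecke newform on $Y_n$ of mean square $1$, with spectral parameter in a fixed compact subset of the tempered spectrum. If $x$ is a uniformly random point of $Y_n$, then $u_n(x)$ converges in law to a standard Gaussian variable.
\end{conj}

The published work on Hecke eigenfunctions in this direction concerns moments of order at most four. In the eigenvalue aspect the third moment was treated by Watson \cite{Watson}. The fourth moment was evaluated by Buttcane and Khan \cite{BK} under the Lindel\"of hypothesis, by Humphries and Khan \cite{HK} for dihedral forms, and unconditionally on the modular surface in the recent preprint \cite{RW}. In the level aspect, Blomer \cite{Blomer} bounded the fourth moment on average, optimally up to a factor $q^{\ve}$. Four moments do not determine a distribution, and higher moments are not given by the triple product formula.

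Gaussian limits are known in other settings: for certain eigenfunctions on the flat torus \cite{Bourgain}, for random superpositions of eigenfunctions \cite{ABL}, and for eigenvectors of random regular graphs \cite{BS}. The work closest to ours is that of Meckes \cite{Meckes}. She proved by Stein's method that a normalized eigenfunction $u$ with eigenvalue $\lambda$ on a compact manifold satisfies
\begin{equation}\label{eq:meckes}
\dTV(u,Z)\le\frac2\lambda\,\bE\bigl||\nabla u|^2-\lambda\bigr|,
\end{equation}
where $Z$ is a standard Gaussian and $\dTV$ is the total variation distance between the laws. She applied this to spheres and flat tori of large dimension, where the eigenfunctions are explicit.

\subsection{Main Results}
We prove a central limit theorem for Hecke eigenfunctions on arithmetic quotients of $\bH^d$, a product of $d$ hyperbolic planes, when $d$ is large.

Let $F$ be a totally real field of degree $d$, with adele ring $\bA$. Let $B$ be a quaternion division algebra over $F$ that is split at every real place, and let $\cR\subset B$ be a maximal order. Put $G=B^\times/F^\times$ and $[G]=G(F)\backslash G(\bA)$. We identify $\cR_\fp$ with $M_2(\cO_\fp)$ at the split primes, and write $K_\fp$ for the image of $\cR_\fp^\times$ in $G(F_\fp)$.

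Fix a finite set $S_0$ of primes with the following property.
\begin{equation}\label{eq:S0}
\parbox{0.82\textwidth}{A totally positive element of $F^\times$ that has even valuation at every prime, and is a square in $F_\fp$ for every $\fp\in S_0$, is a square in $F$.}
\end{equation}
Such a set exists, because only finitely many square classes have all valuations even. If the narrow class number is odd, one may take $S_0=\emptyset$ (see the proof of Lemma \ref{lem:index}). Let $U_\fp$ be the image of the norm one group $\cR_\fp^1$ for $\fp\in S_0$, and let $U_\fp=K_\fp$ otherwise.

Let $\fq$ be a prime of large norm $q$, and put $U^\fq=\prod_{\fp\ne\fq}U_\fp$. Let $I\subset K_\fq$ be the subgroup of matrices that are upper triangular modulo $\fq$. A character $\chi$ of $(\cO_F/\fq)^\times$ defines the character $\chi(x)=\chi(x_{11}/x_{22})$ of $I$. Let $I_1$ be the common kernel of these characters, and let $K_\infty=\mathrm{PSO}(2)^d$. Then
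\[Y(\fq)=G(F)\backslash G(\bA)/K_\infty U^\fq I_1\]
is a finite union of compact quotients of $\bH^d$, of level $\Gamma_1(\fq)$.

We say that a function $f$ on $Y(\fq)$ has \textit{type} $\chi$ if $f(gx)=\chi(x)f(g)$ for $x\in I$. When $\chi^4\ne1$, an automorphic representation of $G(\bA)$ contains at most one line of functions of type $\chi$. We pick in each such line any function $f$ of mean square $1$, and let $\cF(\fq)$ be the resulting set, as $\chi$ runs over the characters with $\chi^4\neq1$. For $f\in\cF(\fq)$ let $\pi_f$ be the representation it generates, and let $\lambda_f=(\lambda_v)_{v|\infty}$ be its eigenvalues under the $d$ Laplacians. The function
\[u_f:=\sqrt2\,\Re f\]
is a real Laplace and Hecke eigenfunction of mean $0$ and mean square $1$. We regard it as a random variable on $[G]$ with its invariant probability measure, and write $\bE$ for the integral over $[G]$.

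Finally, fix a box $\Omega\subset(1/4,\infty)^d$, meaning a product of compact intervals of positive length, and set
\[\cF(\Omega,\fq):=\{f\in\cF(\fq):\lambda_f\in\Omega\}.\]
This family has $\asymp q^2$ members. It omits only $O(q)$ of the eigenfunctions on $Y(\fq)$ with eigenvalues in $\Omega$.

\begin{thmx}\label{thmA}
For all $F$, $B$ and $\Omega$ as above,
\[\limsup_{q\to\infty}\frac1{|\cF(\Omega,\fq)|}\sum_{f\in\cF(\Omega,\fq)}\dTV(u_f,Z)\le\frac2{\sqrt d}.\]
\end{thmx}

The bound depends only on the degree. Markov's inequality gives the following consequence.

\begin{cor}\label{cor}
If $q$ is sufficiently large in terms of the fixed data, then $\dTV(u_f,Z)\le d^{-1/4}$ for all $f\in\cF(\Omega,\fq)$ outside a subset of proportion at most $3d^{-1/4}$. In particular, along any sequence of totally real fields with $d\to\infty$, and with levels growing fast enough, almost all $u_f$ converge to the standard Gaussian in total variation.
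\end{cor}

\begin{remark}
We know of no earlier published result that gives a Gaussian limit law for individual Hecke eigenfunctions on locally symmetric spaces of non-compact type. We stress that Conjecture \ref{conj} is \textit{not} proved here for a fixed symmetric space. For fixed $d$ we obtain it on average and up to the error $2/\sqrt d$, which says nothing when $d\le4$.
\end{remark}

Berry's prediction also describes the shape of an eigenfunction near a random point. Let $G_\infty^+=\mathrm{PSL}_2(\bR)^d$, and let $o=(i,\dots,i)\in\bH^d$. For $z=xo$ with $x\in G_\infty^+$ we write $u_f(gz)=u_f(gx)$. For random $g\in[G]$, the map $z\mapsto u_f(gz)$ is a random field on $\bH^d$. The \textit{Gaussian wave} with eigenvalues $\lambda$ is the centered Gaussian field whose covariance is the spherical function $\Xi_\lambda(z,z')$. Our second result compares the characteristic functions of these two fields.

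\begin{thmx}\label{thmB}
Let $a_1,\dots,a_r\in\bR$. Let $z_1,\dots,z_r\in\bH^d$, and suppose that each coordinate of each $z_j$ lies within hyperbolic distance $\rho$ of $i$. Then
\begin{multline*}
\limsup_{q\to\infty}\frac1{|\cF(\Omega,\fq)|}\sum_{f\in\cF(\Omega,\fq)}\Bigl|\bE\exp\Bigl(i\sum_ja_ju_f(gz_j)\Bigr)-\exp\Bigl(-\frac12\sum_{j,l}a_ja_l\,\Xi_{\lambda_f}(z_j,z_l)\Bigr)\Bigr|\\
\le\frac{e^{2\rho}}{\sqrt d}\Bigl(\sum_j|a_j|\Bigr)^2.
\end{multline*}
\end{thmx}

Both theorems follow from a variance bound that is meaningful in every degree. Let $\cD$ be the real algebra of operators generated by right translations by $G_\infty^+$ and by its Lie algebra. Let $e_\lambda$ be a unit $K_\infty$-fixed vector in the spherical unitary representation of $G_\infty^+$ with eigenvalues $\lambda$, and let $\mu$ be the Plancherel measure on $[1/4,\infty)^d$. For $D_1,\dots,D_n\in\cD$ we form the real Gram matrix
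\[M(\lambda)=\bigl(\langle D_je_\lambda,D_le_\lambda\rangle\bigr)_{j,l}.\]

\begin{thmx}\label{thmC}
Let $d\ge1$ and $D_1,\dots,D_n\in\cD$. There are subsets $\cG(\fq)\subset\cF(\Omega,\fq)$ with $|\cG(\fq)|\sim|\cF(\Omega,\fq)|$ such that
\[\limsup_{q\to\infty}\frac1{|\cF(\Omega,\fq)|}\sum_{f\in\cG(\fq)}\bE\Bigl(\sum_{j=1}^n(D_ju_f)^2-\tr M(\lambda_f)\Bigr)^2\le\frac2{\mu(\Omega)}\int_\Omega\tr\bigl(M(\lambda)^2\bigr)\,d\mu(\lambda).\]
\end{thmx}

\begin{remark}
The variance of the same quadratic expression in the Gaussian wave is exactly $2\tr(M(\lambda)^2)$. The variance is a difference of two much larger quantities when $n$ is large. So a fourth moment bound that lost a factor $q^\ve$, or even a constant factor, would not give Theorem \ref{thmA}.
\end{remark}

\begin{remark}
Fourth moments were expressed as $L^2$-norms of theta functions by Khayutin and Steiner \cite{KS} and by Khayutin, Nelson and Steiner \cite{KNS}, in their work on sup-norms. The construction of a theta function from the pretrace formula and the Kirillov model follows Nelson \cite{Nelson}. We obtain the exact constant by averaging over the nebentypus. This turns the $L^2$-norm into a lattice sum whose main term can be computed by Poisson summation and Siegel's mean value formula.
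\end{remark}

\subsection{Paper Outline and Notations}
In \S\ref{sec:family} we count the family and show that partial adjoint $L$-values are usually close to $1$. In \S\ref{sec:moment} we bound the fourth moment weighted by these $L$-values, and then remove the weight to prove Theorem \ref{thmC}. In \S\ref{sec:stein} we deduce Theorems \ref{thmA} and \ref{thmB}.

All asymptotic notation refers to $q\to\infty$. Implied constants may depend on all fixed data, but never on $\fq$, $\chi$ or $f$. Let $S_1$ consist of the real places, the primes of $S_0$, the primes ramified in $B$, and the primes dividing twice the discriminant of $F$. The letter $S$ denotes a fixed finite set of places containing $S_1$, and $S'=S\cup\{\fq\}$. A superscript $S$ on an Euler product removes the factors in $S$. For $\fn$ coprime to $S_1$ and $\fq$, the Hecke eigenvalue $a_f(\fn)$ is the $\fn$-th Dirichlet coefficient of $L(s,\pi_f)$ in the unitary normalization. It is real. We write
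\[n(x)=\sm1x01,\qquad a(y)=\sm y001,\qquad m(t)=\sm t00{t^{-1}}.\]

\section{The Family $\cF(\fq)$}\label{sec:family}

\subsection{Local Components}
Suppose that $\pi$ contains a non-zero function on $Y(\fq)$ of type $\chi$, with $\chi^4\ne1$. Then $\pi$ is infinite dimensional, and $\pi_\fq$ is the principal series induced from $(\eta,\eta^{-1})$, where $\eta$ restricts to $\chi$ on $\cO_\fq^\times$. Its vectors of type $\chi$ form a line, and so do its vectors of type $\bar\chi$. At a prime ramified in $B$, the component $\pi_\fp$ is a character. At every other prime $\fp\ne\fq$ it is a quadratic twist of an unramified principal series, and $\dim\pi_\fp^{U_\fp}=1$ by the Iwasawa decomposition. The $K_\infty$-fixed vectors of $\pi_\infty$ also form a line. This justifies the definition of $\cF(\fq)$.

By self-duality and multiplicity one we have $\bar\pi_f=\pi_f$. Hence $\bar f$ spans the line of type $\bar\chi$ in $\pi_f$. We denote by $\pi_f'$ the Jacquet--Langlands transfer \cite{JL} of $\pi_f$ to $\PGL_2(\bA)$. It is cuspidal. It is not dihedral, since it is special at the primes ramified in $B$.

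\subsection{Measures and Test Functions}
Let $\psi$ be the standard character of $\bA/F$, and put $\langle x,y\rangle=\Tr(x\bar y)$ on $B$. We give $F_v$ and $B_v$ their self-dual measures, and put $d^\times y=dy/|y|$. The measure on $G(F_v)$ is the quotient of $dx/|\Nrd x|^2$ by $d^\times y$. The product of these is the Tamagawa measure, for which $[G]$ has volume $2$ \cite{Weil}. For $\fp\notin S_1$ we have $\vol(K_\fp)=\zeta_\fp(2)^{-1}$, and so
\[\vol(I)=\frac{q-1}{q^2},\qquad\vol(I_1)=\frac1{q^2}.\]
Integrals over $[G]$, $[\SL_2]$ and $[\PGL_2]$ are always taken with respect to the \textit{probability} measure. The pretrace formula then reads
\begin{equation}\label{eq:pretrace}
\sum_{\gamma\in G(F)}\varphi(g_1^{-1}\gamma g_2)=\frac12\sum_e(R(\varphi)e)(g_1)\overline{e(g_2)}
\end{equation}
for $\varphi\in C_c^\infty(G(\bA))$, where $R$ is right translation and $e$ runs over an orthonormal basis of $L^2([G])$. We set
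\[V:=\frac{2q^2}{\vol(U^\fq)}\asymp q^2.\]
We fix a compact set $\cC$ with $G(\bA)=G(F)\cC$, chosen so that $\cC=\cC^\fq\times K_\fq$ for all large $q$.

A bi-$K_\infty$-invariant function $k\in C_c^\infty(G_\infty^+)$ acts on $e_\lambda$ by a scalar $h(\lambda)$, and
\begin{equation}\label{eq:inversion}
k(x)=\int h(\lambda)\langle xe_\lambda,e_\lambda\rangle\,d\mu(\lambda).
\end{equation}
The measure $\mu$ has a positive continuous density on $(1/4,\infty)^d$, of polynomial growth. Let $\cP$ be the algebra of all such functions $h$. Write $\lambda_v=1/4+r_v^2$. By the Paley--Wiener theorem, $\cP$ contains every product $\prod_vh_v(r_v)$ of even functions with smooth compactly supported Fourier transforms. By the Stone--Weierstrass theorem, $\cP$ is dense in $C_0([0,\infty)^d)$.

\subsection{Hecke Eigenvalues on Average}

\begin{lemma}\label{lem:trace}
Let $h=h_1|h_0|^2$ with $h_0\in\cP$ and $h_1\in\cP\cup\{1\}$. Let $\fn$ be coprime to $S_1$, with $N(\fn)\le q^{1/2}$. Then
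\begin{equation}\label{eq:trace}
\sum_{f\in\cF(\fq)}h(\lambda_f)a_f(\fn)=V\frac{\one_{\fn=\square}}{N(\fn)^{1/2}}\int h\,d\mu+O(qN(\fn)).
\end{equation}
Moreover, each type $\chi$ occurs $O(q)$ times in $\cF(\Omega,\fq)$, and for every continuous function $b$ on $\Omega$,
\begin{equation}\label{eq:weyl}
\lim_{q\to\infty}\frac1V\sum_{f\in\cF(\Omega,\fq)}b(\lambda_f)=\int_\Omega b\,d\mu.
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be the test function that acts on $L^2(Y(\fq))$ as $h(\lambda)$ times the normalized $\fn$-th Hecke operator, and kills the orthogonal complement. Suppose $\varphi(g^{-1}\gamma g)\ne0$. Then $\delta=(\Tr\gamma)^2/\Nrd\gamma-4$ lies in $\fq\fn^{-1}$ and is bounded at the real places. For large $q$ this forces $\delta=0$, and hence $\gamma=1$, because $B$ is a division algebra. By \eqref{eq:pretrace} the trace equals $2\varphi(1)$, which is the main term in \eqref{eq:trace}.

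Now fix any $\chi$. Take the test function attached to $|h_0|^2$ and $\fn=\cO_F$, and replace its component at $\fq$ by $\vol(I)^{-1}\bar\chi\one_I$. It is of size $O(q)$, and for $g\in\cC$ only $O(1)$ elements $\gamma$ contribute. Hence the sum of $|h_0(\lambda)|^2$ over an eigenbasis of the functions of type $\chi$ is $O(q)$. The Hecke operator has norm $O(N(\fn))$, and at most four characters satisfy $\chi^4=1$. Removing them gives \eqref{eq:trace}. Choosing $|h_0|\ge1$ on $\Omega$ gives the second assertion.

For the last one, keep this $h_0$. The measures $V^{-1}\sum_f|h_0(\lambda_f)|^2\delta_{\lambda_f}$ have bounded mass. By \eqref{eq:trace} and the density of $\cP$, they converge vaguely to $|h_0|^2\mu$. Since $\mu(\partial\Omega)=0$, this implies \eqref{eq:weyl}.
\end{proof}

\subsection{Adjoint $L$-values}
The next lemma is proved by the usual combination of a zero density estimate and a short Euler product, as in \cite{CM}. We quote the following case of a theorem of Humphries and Thorner \cite[Theorem 1.1]{HT}. Let $\mathcal S$ be a set of cuspidal representations of $\GL_3(\bA)$ with trivial central character and analytic conductor at most $Q$. Then the total number of zeros of their $L$-functions with $\Re s\ge\beta$ and $|\Im s|\le T$ is
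\begin{equation}\label{eq:density}
\ll_{d,\ve}\bigl(|\mathcal S|^4(QT^d)^{56}\bigr)^{1-\beta+\ve}\qquad(0\le\beta\le1,\ T\ge1).
\end{equation}

\begin{lemma}\label{lem:adjoint}
Let $\ve>0$. If $S$ is large enough, then $\zeta_F^S(2)\le1+\ve$, and for all large $q$ the inequality
\[L^{S'}(1,\pi_f,\Ad)\ge1-\ve\]
fails for at most $\ve|\cF(\Omega,\fq)|$ forms $f\in\cF(\Omega,\fq)$.
\end{lemma}

\begin{proof}
By \cite{GJ}, the lift $\Pi=\Ad\pi_f'$ is cuspidal on $\GL_3(\bA)$. Its analytic conductor is $O(q^2)$. By \eqref{eq:density} there is $\delta=\delta(d)\in(0,1/8)$ such that only $O(q^{1/2})$ of these $\Pi$ have a zero with $\Re s\ge1-2\delta$ and $|\Im s|\le q$. The component $\Pi_\fq$ determines $\chi$ up to four choices. By Lemma \ref{lem:trace}, we may therefore discard the corresponding $O(q^{3/2})$ forms $f$.

For the remaining forms, the convexity bound and the Borel--Carath\'eodory inequality give $\log L^{S'}(s,\Pi)\ll\log q$ for $\Re s\ge1-\delta$ and $|\Im s|\le q/2$. Put $X=(\log q)^{2/\delta}$, and consider
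\[\frac1{2\pi i}\int_{(2)}\log L^{S'}(1+s,\Pi)\,\Gamma(s)X^s\,ds.\]
Moving the part $|\Im s|\le q/2$ of the contour to $\Re s=-\delta$ shows that this equals $\log L^{S'}(1,\Pi)+o(1)$. On the other hand, we may integrate term by term. The Satake parameters of $\Pi$ are at most $N(\fp)^{7/32}$ in size \cite{BB}, so
\[\log L^{S'}(1,\Pi)=P(f)+O(\tau_S)+o(1),\]
where
\[P(f)=\sum_{\fp\notin S,\ N(\fp)\le X^2}\frac{a_f(\fp^2)}{N(\fp)}e^{-N(\fp)/X},\qquad\tau_S=\sum_{\fp\notin S}N(\fp)^{-3/2}.\]
The constant in $O(\tau_S)$ is absolute.

Choose $h_0\in\cP$ with $|h_0|\ge1$ on $\Omega$. Expand $P(f)^2$ using $a_f(\fp^2)^2=a_f(\fp^4)+a_f(\fp^2)+1$, and apply \eqref{eq:trace}. This gives
\[\frac1V\sum_{f\in\cF(\Omega,\fq)}P(f)^2\le(3\tau_S+\tau_S^2)\int|h_0|^2d\mu+o(1).\]
As $S$ grows we have $\tau_S\to0$. The lemma follows from Chebyshev's inequality and \eqref{eq:weyl}.
\end{proof}

\section{The Fourth Moment}\label{sec:moment}

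For a tensor $\tD=\sum_jD_j\otimes D_j'\in\cD\otimes\cD$ we define
\[Q_\tD f:=\sum_jD_jf\cdot D_j'f,\qquad N_\tD(\lambda):=\Bigl\|\sum_jD_je_\lambda\otimes D_j'e_\lambda\Bigr\|^2.\]
There is no complex conjugation in $Q_\tD f$. The function $N_\tD$ is continuous and of polynomial growth. Most of this section is devoted to the following weighted bound.

\begin{prop}\label{prop:moment}
For $h\in\cP$ and $\tD\in\cD\otimes\cD$,
\[\limsup_{q\to\infty}\frac1V\sum_{f\in\cF(\fq)}|h(\lambda_f)|^2L^{S'}(1,\pi_f,\Ad)\,\bE|Q_\tD f|^2\le2\,\zeta_F^S(2)^2\int|h|^2N_\tD\,d\mu.\]
\end{prop}

Let $k$ correspond to $h$. Define $k_\tD\in C_c^\infty(G_\infty^+)$ by applying $\tD$ to $k(g_1^{-1}xg_2)$ in the variables $(g_1,g_2)$, and then setting $g_1=g_2=1$. By \eqref{eq:inversion} we have $k_\tD(x)=\int h(\lambda)\sum_j\langle xD_j'e_\lambda,D_je_\lambda\rangle d\mu(\lambda)$. The Plancherel formula gives
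\begin{equation}\label{eq:plancherel}
\|k_\tD\|^2=\int|h|^2N_\tD\,d\mu.
\end{equation}

\subsection{A Theta Identity}
Let $\omega$ be the Weil representation of $\SL_2(\bA)$ on Schwartz--Bruhat functions on $B_\bA$. Thus
\[\omega(n(x))\Phi(z)=\psi(x\Nrd z)\Phi(z),\qquad\omega(m(t))\Phi(z)=|t|^2\Phi(tz),\]
and the Weyl element acts by the Fourier transform. For $\sigma\in[\SL_2]$ and $g\in[G]$ put
\[\theta(\sigma,g;\Phi)=\sum_{\gamma\in B}(\omega(\sigma)\Phi)(g^{-1}\gamma g).\]
We will need one index computation. Let $J=\prod_{\fp\notin S_0}\cO_\fp^\times$, and let $\nu=[\bA^\times:F^\times\bA^{\times2}J]$. Condition \eqref{eq:S0} says that $F^\times\cap\bA^{\times2}J=F^{\times2}$.

\begin{lemma}\label{lem:index}
We have $\nu=\prod_{\fp\in S_0}[\cO_\fp^\times:\cO_\fp^{\times2}]$.
\end{lemma}

\begin{proof}
Let $\mathrm{Cl}$ and $\mathrm{Cl}^+$ be the class group and the narrow class group. Let $\mathrm{Sel}$ be the group of square classes with all valuations even, and let $\mathrm{Sel}^+$ be its totally positive subgroup. Then $|\mathrm{Sel}|=|\cO_F^\times/\cO_F^{\times2}|\,|\mathrm{Cl}[2]|=2^d|\mathrm{Cl}/2|$. The exact sequence
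\[1\to\mathrm{Sel}^+\to\mathrm{Sel}\to\{\pm1\}^d\to\mathrm{Cl}^+/2\to\mathrm{Cl}/2\to1\]
shows that $|\mathrm{Sel}^+|=|\mathrm{Cl}^+/2|$. The lemma now follows from the exact sequence
\[1\to\mathrm{Sel}^+\to\prod_{\fp\in S_0}\cO_\fp^\times/\cO_\fp^{\times2}\to\bA^\times/F^\times\bA^{\times2}J\to\mathrm{Cl}^+/2\to1,\]
in which injectivity on the left is \eqref{eq:S0}.
\end{proof}

Let $\varpi$ be a uniformizer at $\fq$, and let $\fO\subset M_2(\cO_\fq)$ be the order of matrices that are upper triangular modulo $\fq$. Its dual lattice is
\[\fO^\sharp=\left\{\sm*{b/\varpi}c*:\ b,c,*\in\cO_\fq\right\}.\]
We identify $\fO^\sharp/\fO$ with $\bF_q^2$ by means of $(b,c)$. The element $w=\sm0{1/\varpi}10$ normalizes $I$ and interchanges the types $\chi$ and $\bar\chi$. The coset $w\fO^\times$ is the subset of $\fO^\sharp$ on which $b$ and $c$ are units.

Fix $\chi$ with $\chi^4\ne1$. For $v\in S'$ we choose functions $\varphi_v$ on $G(F_v)$ and $W_v\in C_c^\infty(F_v^\times)$ as follows.
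\begin{itemize}
\item At the real places, $\varphi_\infty=k_\tD$, and each $W_v$ is a fixed non-zero function supported in $\bR_{>0}$.
\item For $\fp\in S$, $\varphi_\fp=\vol(U_\fp)^{-1}\one_{U_\fp}$. The function $W_\fp$ is the indicator of $\cO_\fp^{\times2}$ if $\fp\in S_0$, and of $\cO_\fp^\times$ otherwise.
\item At $\fq$, the function $\varphi_\fq$ is supported on $wI$, with $\varphi_\fq(wx)=\vol(I)^{-1}\chi(x)$ for $x\in I$. The function $W_\fq$ is the indicator of $\varpi^{-1}\cO_\fq^\times$.
\end{itemize}
We define a Schwartz--Bruhat function $\Phi_\chi=\otimes_v\Phi_v$ by
\[\Phi_v(z)=|\Nrd z|^{-1}W_v(\Nrd z)\varphi_v(z)\quad(v\in S'),\qquad\Phi_v=\zeta_v(2)\one_{\cR_v}\quad(v\notin S').\]
Here the real places are taken together, and $\Phi_v$ vanishes off $B_v^\times$ for $v\in S'$. The part $\Phi^\fq=\otimes_{v\ne\fq}\Phi_v$ does not depend on $\chi$. The component at $\fq$ is the function on $\fO^\sharp/\fO$ given by
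\begin{equation}\label{eq:Phiq}
\Phi_\fq(b,c)=\frac q{q-1}\,\chi(c/b)\,\one_{bc\ne0}.
\end{equation}

Put $C_S=\prod_{v\in S}\int|W_v|^2d^\times y$. For $v\in S$ our choice of measures gives
\[\|\Phi_v\|^2=\int_{G(F_v)}|\varphi_v(x)|^2\int_{F_v^\times}|W_v(y^2\Nrd x)|^2\,d^\times y\,dx.\]
On the support of $\varphi_v$ the inner integral equals $\int|W_v|^2d^\times y$, multiplied by $[\cO_v^\times:\cO_v^{\times2}]$ if $v\in S_0$. For $v\notin S'$ we have $\|\Phi_v\|^2=\zeta_v(2)/\vol(K_v)$. Lemma \ref{lem:index} therefore yields
\begin{equation}\label{eq:norm}
\|\Phi^\fq\|^2=\frac{\nu\,C_S\,\zeta_F^{S'}(2)}{\vol(U^\fq)}\,\|k_\tD\|^2.
\end{equation}

\begin{lemma}\label{lem:theta}
For every $g\in[G]$,
\[\int_{[\SL_2]}|\theta(\sigma,g;\Phi_\chi)|^2d\sigma=\frac{\nu\,C_S(1-q^{-1})}{\zeta_F^{S'}(2)}\sum_{\substack{f\in\cF(\fq)\\ \text{of type }\chi}}|h(\lambda_f)|^2L^{S'}(1,\pi_f,\Ad)\,|Q_\tD f(g)|^2.\]
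\end{lemma}

\begin{proof}
For $y\in\bA^\times$ define $\varphi_y=\otimes_v\varphi_{y,v}$ as follows. If $v\in S'$, then $\varphi_{y,v}=W_v(y_v)\varphi_v$. If $v\notin S'$, then $\varphi_{y,v}$ is $|y_v|\zeta_v(2)$ times the indicator of the image of $\{x\in\cR_v:\Nrd x\in y_v\cO_v^\times\}$. The latter function acts on $f$ by $|y_v|^{1/2}a_f(y_v)$, which is read as $0$ if $y_v\notin\cO_v$.

The operator $R(\varphi_\fq)$ is the projection to type $\bar\chi$ followed by $R(w)$. So it sends $\bar f$ to $\epsilon_ff$ with $|\epsilon_f|=1$. We write down \eqref{eq:pretrace} with $k$ at the real places, apply $\tD$, and set $g_1=g_2=g$. The result is
\begin{equation}\label{eq:kernel}
\sum_{\gamma\in G(F)}\varphi_y(g^{-1}\gamma g)=\frac12\sum_fc_fW_f(y),\qquad c_f=\epsilon_fh(\lambda_f)Q_\tD f(g),
\end{equation}
where $f$ runs over the forms of type $\chi$ and
\[W_f(y)=\prod_{v\in S'}W_v(y_v)\prod_{v\notin S'}|y_v|^{1/2}a_f(y_v).\]

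Every Kirillov model contains $C_c^\infty(F_v^\times)$. Hence there is a smooth cusp form $f'\in\pi_f'$, spherical outside $S'$, with
\[f'(n(x)a(y))=\sum_{\tau\in F^\times}\psi(\tau x)W_f(\tau y).\]
It is right invariant under $a(J)$. The Rankin--Selberg formula for the norm \cite[Proposition 6]{Wald}, written for the probability measure, is
\begin{equation}\label{eq:RS}
\int_{[\PGL_2]}|f'|^2=\frac{L^{S'}(1,\pi_f,\Ad)}{\zeta_F^{S'}(2)}\prod_{v\in S'}\int|W_v|^2d^\times y=\frac{L^{S'}(1,\pi_f,\Ad)}{\zeta_F^{S'}(2)}\,C_S(1-q^{-1}).
\end{equation}
Set $\Theta=\sum_fc_ff'$. The coefficients $c_f$ decay rapidly in $\lambda_f$. The Sobolev norms of $f'$ grow polynomially, since the Lie algebra acts in the Kirillov model by differential operators with coefficients polynomial in $\lambda_f$. So the series converges in $L^2$ and locally uniformly. By \eqref{eq:kernel},
\begin{equation}\label{eq:Theta}
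\Theta(n(x)a(y))=2\sum_{\tau\in F^\times}\psi(\tau x)\sum_{\gamma\in G(F)}\varphi_{\tau y}(g^{-1}\gamma g).
\end{equation}
Inspecting the supports place by place, we see that a non-zero term has
\begin{equation}\label{eq:support}
\tau y\in\Nrd(\gamma)\,\bA^{\times2}J.
\end{equation}

Take $y=t^2$. By \eqref{eq:support} and \eqref{eq:S0}, the class $\gamma$ then has exactly two lifts to $B^\times$ of reduced norm $\tau$. Moreover $\varphi_{\Nrd z}(z)=|\Nrd z|\,\Phi_\chi(z)$ for $z\in B_\bA^\times$, and $\Phi_\chi(0)=0$. Thus \eqref{eq:Theta} becomes
\[\Theta(n(x)m(t))=|t|^2\sum_{\gamma\in B}\psi(x\Nrd\gamma)\Phi_\chi(tg^{-1}\gamma g)=\theta(n(x)m(t),g;\Phi_\chi).\]
The upper triangular matrices have dense image in $[\SL_2]$ and in $[\PGL_2]$, by weak approximation on the projective line. Hence $\Theta=\theta(\cdot,g;\Phi_\chi)$ on $\SL_2(\bA)$.

For the same reason, \eqref{eq:support} shows that $\Theta$ is supported on the subset of $[\PGL_2]$ where the determinant lies in $F^\times\bA^{\times2}J$. This subset has measure $1/\nu$. It is a single orbit of $\SL_2(\bA)a(J)$, and its invariant probability measure is the push-forward of that of $[\SL_2]\times J$. Therefore
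\[\int_{[\SL_2]}|\theta(\sigma,g;\Phi_\chi)|^2d\sigma=\nu\int_{[\PGL_2]}|\Theta|^2.\]
The representations $\pi_f'$ are distinct, so the forms $f'$ are orthogonal. The lemma follows from \eqref{eq:RS}.
\end{proof}

\subsection{Averaging over the Nebentypus}
Let $\cE$ be the space of functions on $B_\fq$ that are supported on $\fO^\sharp$ and periodic under $\fO$, with the norm of $\ell^2(\bF_q^2)$. On $\fO^\sharp$ we have $\Nrd\equiv-bc/\varpi$ modulo $\cO_\fq$. The group $\SL_2(\cO_\fq)$ acts unitarily on $\cE$, through the Weil representation of $\SL_2(\bF_q)$ attached to the form $-bc$. For a character $\xi$ of $\bF_q^\times$ put
\[\cE_\xi=\{\Phi\in\cE:\ \Phi(t^{-1}b,tc)=\xi(t)\Phi(b,c)\text{ for all }t\in\bF_q^\times\}.\]
The Fourier transform in $b$ turns the Weil representation into the linear action on functions on $\bF_q^2$, and turns $\cE_\xi$ into the space of functions homogeneous of degree $\xi$. So each $\cE_\xi$ is invariant. If $\xi^2\ne1$, it is an irreducible principal series representation of dimension $q+1$.

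We introduce
\[H(\sigma,g)=\sum_{x\in\fO^\sharp/\fO}|\theta(\sigma,g;\one_{x+\fO}\otimes\Phi^\fq)|^2,\qquad H^\flat(\sigma,g)=\sum_e|\theta(\sigma,g;e\otimes\Phi^\fq)|^2,\]
where $e$ runs over an orthonormal basis of $\bigoplus_{\xi\ne1}\cE_\xi$. The function $H^\flat$ is right $\SL_2(\cO_\fq)$-invariant. Each such $e$ vanishes at the origin, so
\begin{equation}\label{eq:flat}
H^\flat(\sigma,g)\le\sum_{x\ne0}|\theta(\sigma,g;\one_{x+\fO}\otimes\Phi^\fq)|^2\le H(\sigma,g).
\end{equation}

By \eqref{eq:Phiq}, the function $\Phi_\fq$ lies in $\cE_{\chi^2}$ and has squared norm $q^2$. We average over $\SL_2(\cO_\fq)$ and use Schur orthogonality. Since each $\xi$ is the square of at most two characters, we get
\begin{equation}\label{eq:schur}
\sum_{\chi^4\ne1}\int_{[\SL_2]}|\theta(\sigma,g;\Phi_\chi)|^2d\sigma\le\frac{2q^2}{q+1}\int_{[\SL_2]}H^\flat(\sigma,g)\,d\sigma.
\end{equation}

\subsection{The Geometric Side}

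\begin{lemma}\label{lem:geometric}
We have
\[\int_{[\SL_2]}\bE H^\flat(\sigma,g)\,d\sigma\le2q\|\Phi^\fq\|^2+o(q).\]
\end{lemma}

\begin{proof}
Let $t$ run over $1,2,4,\dots$, embedded diagonally at the real places. By reduction theory there is a compact set $\cC'\subset\SL_2(\bA)$ such that the images $X_t$ of the sets $m(t)\cC'$ cover $[\SL_2]$. The set $X_t$ has measure $O(t^{-2d})$. We may assume that the component of $\cC'$ at $\fq$ is $\SL_2(\cO_\fq)$. We split the range of $t$ at
\[T=q^{2/(5d)}.\]

For a non-negative function $E$ on $[G]$ we have
\[\bE E\ll\sup_{g^\fq\in\cC^\fq}\int_{K_\fq}E(g^\fq\kappa)\,d\kappa.\]
As $\kappa$ varies, $\kappa\fO\kappa^{-1}$ is the ring of integral matrices preserving a uniformly random line in $\bF_q^2$. Note that $\zeta_\fq(2)\one_{\cR_\fq}\otimes\Phi^\fq$ does not depend on $\fq$. This makes the estimates below uniform. We write $|\cdot|$ for a fixed norm on $B\otimes_{\mathbb Q}\bR$. We put $\Lambda=N_0^{-1}\cR$ for a sufficiently divisible fixed integer $N_0$, and let $A$ be an arbitrarily large constant.

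\medskip
\noindent\textbf{The range $t\le T$.}
Here we bound $H^\flat$ by $H$. Define the Wigner transform
\[\cW\Phi(\alpha,\beta)=\int\Phi(z+\alpha/2)\overline{\Phi(z-\alpha/2)}\,\psi(\langle z,\beta\rangle)\,dz.\]
Checking on generators gives $\cW(\omega(\sigma)\Phi)(\alpha,\beta)=\cW\Phi((\alpha,\beta)\sigma)$. Poisson summation in $z$ gives
\[|\theta(\sigma,g;\Phi)|^2=\sum_{\alpha,\beta\in B}\cW\Phi\bigl((g^{-1}\alpha g,g^{-1}\beta g)\sigma\bigr).\]
At $\fq$ we have $\vol(\fO^\sharp)=q$, and so
\[\sum_{x\in\fO^\sharp/\fO}\cW\one_{x+\fO}(\alpha,\beta)=\one_\fO(\alpha)\int_{\fO^\sharp}\psi(\langle z,\beta\rangle)\,dz=q\,\one_\fO(\alpha)\one_\fO(\beta).\]
With $\Psi=\one_{\fO\times\fO}\otimes\cW\Phi^\fq$ we conclude that
\begin{equation}\label{eq:poisson}
H(\sigma,g)=q\sum_{\alpha,\beta\in B}\Psi\bigl((g^{-1}\alpha g,g^{-1}\beta g)\sigma\bigr).
\end{equation}

Let $H_0(\sigma)$ be the contribution of the scalar pairs $(\alpha,\beta)\in F^2$. By Siegel's mean value formula \cite{Weil}, it is integrable and
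\[\int_{[\SL_2]}H_0=q\Bigl(\Psi(0,0)+\int_{\bA^2}\Psi(\alpha,\beta)\,d\alpha\,d\beta\Bigr).\]
We have $\Psi(0,0)=\|\Phi^\fq\|^2$. In the second term, split $z$ into its scalar and traceless parts and use Fourier inversion in $\beta$. This gives $\int\Phi^\fq(z)\overline{\Phi^\fq(-\bar z)}\,dz$, which is at most $\|\Phi^\fq\|^2$ in absolute value. The function $\zeta_\fq(2)^2H_0/q$ does not depend on $\fq$, and the sets $\bigcup_{t\le T}X_t$ exhaust $[\SL_2]$ as $q\to\infty$. Hence the integral of $H_0$ over $\bigcup_{t\le T}X_t$ is at most $2q\|\Phi^\fq\|^2+o(q)$.

We turn to the other pairs. Let $\sigma\in m(t)\cC'$ and $g=g^\fq\kappa\in\cC$. A term of the sum in \eqref{eq:poisson} vanishes unless $\alpha,\beta\in\Lambda\cap\kappa\fO\kappa^{-1}$, and it is
\[\ll(1+t|\alpha|)^{-A}(1+|\beta|/t)^{-A}.\]
The sum of this majorant over $\Lambda^2$ is $O(t^{4d})$. If $\alpha$ or $\beta$ is non-scalar modulo $\fq$, then it preserves at most two lines, so the pair occurs for a proportion at most $2/(q+1)$ of the $\kappa$. If instead $\gamma\in\Lambda\setminus F$ is scalar modulo $\fq$, then $\Nrd(\gamma-\bar\gamma)$ is a non-zero element of $N_0^{-2}\fq^2$, and so $|\gamma|\gg q^{1/d}$. Since $t\le q^{2/(5d)}$, the pairs containing such an element contribute $O(1)$ to $H$. Thus $\bE|H-H_0|\ll t^{4d}$ on $X_t$. The total error from this range is
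\[\ll\sum_{t\le T}t^{-2d}\,t^{4d}\ll q^{4/5}.\]

\medskip
\noindent\textbf{The range $t>T$.}
By the invariance of $H^\flat$ we may take $\sigma\in m(t)\cC'$ with $\sigma_\fq=1$. Let $g=g^\fq\kappa\in\cC$. Then
\[|\theta(\sigma,g;\one_{x+\fO}\otimes\Phi^\fq)|\ll t^{2d}\sum_{\gamma\in\Lambda_x}(1+t|\gamma|)^{-A},\qquad\Lambda_x=\{\gamma\in\fq^{-1}\Lambda:\kappa^{-1}\gamma\kappa\in x+\fO\}.\]
The set $\Lambda_x$ lies in one coset of $\Lambda$, so the last sum is $O(1)$. By \eqref{eq:flat},
\begin{equation}\label{eq:cusp}
H^\flat(\sigma,g)\ll t^{4d}\sum_{x\ne0}\sum_{\gamma\in\Lambda_x}(1+t|\gamma|)^{-A}.
\end{equation}
Every $\gamma$ in this sum satisfies
\begin{equation}\label{eq:gamma}
\gamma\in\fq^{-1}\Lambda\setminus\{0\},\qquad\Tr\gamma\in N_0^{-1}\cO_F,\qquad\Nrd\gamma\in N_0^{-2}\fq^{-1}.
\end{equation}
As $B$ is a division algebra, this implies $|\gamma|^{2d}\gg1/q$.

Fix a small $\ve>0$. The lattice $\fq^{-1}\Lambda$ has $O(1+q^4r^{4d})$ points of norm at most $r$. Together with the lower bound on $|\gamma|$, this shows that the terms with $t|\gamma|>q^\ve$ contribute $O(1)$ after summing over $t$, once $A$ is large.

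In the remaining terms we have $t^{2d}\ll q^{1+2d\ve}$ and $|\gamma|\le r:=q^\ve/T=o(1)$. For large $q$ it follows that $\Tr\gamma=0$ and $\gamma\notin\Lambda$. Since $\kappa^{-1}\gamma\kappa\in\fO^\sharp$, the reduction of $\varpi\gamma$ modulo $\fq$ is then a non-zero nilpotent matrix whose kernel is the line attached to $\kappa$. So a given $\gamma$ occurs for a proportion at most $1/(q+1)$ of the $\kappa$. Let $\cN$ be the number of traceless $\gamma$ with $|\gamma|\le r$ that satisfy \eqref{eq:gamma}. By \eqref{eq:cusp}, the whole range $t>T$ contributes
\[\ll1+\sum_{t^{2d}\ll q^{1+2d\ve}}t^{-2d}\,t^{4d}\,\frac\cN q\ll1+q^{2d\ve}\cN.\]

It remains to bound $\cN$. In a standard basis of the traceless quaternions,
\[\Nrd\gamma=-b_1x^2-b_2(y^2-b_1z^2),\]
where $b_1,b_2\in\cO_F$ are non-zero and $b_1$ is not a square. The coordinates $x,y,z$ lie in $N_1^{-1}\fq^{-1}$ for a fixed integer $N_1$, and they are $O(r)$ at every real place. Hence there are $O(1+qr^d)$ choices for $x$ and $O(1+qr^{2d})$ choices for $\Nrd\gamma$. These determine $y^2-b_1z^2$. Now $N_1q(y+z\sqrt{b_1})$ is an algebraic integer in the fixed field $F(\sqrt{b_1})$, with given norm and with all conjugates $O(q)$. By the divisor bound and Dirichlet's unit theorem there are $O(q^\ve)$ such integers. Altogether
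\[\cN\ll q^{3/5}\cdot q^{1/5}\cdot q^{(3d+1)\ve}.\]
For small $\ve$, the contribution of this range is therefore $o(q)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Sum the identity of Lemma \ref{lem:theta} over $\chi$ and integrate over $g$. By \eqref{eq:schur} and Lemma \ref{lem:geometric},
\[\frac{\nu\,C_S(1-q^{-1})}{\zeta_F^{S'}(2)}\sum_{f\in\cF(\fq)}|h(\lambda_f)|^2L^{S'}(1,\pi_f,\Ad)\,\bE|Q_\tD f|^2\le4q^2\|\Phi^\fq\|^2+o(q^2).\]
By \eqref{eq:norm} we have $4q^2\|\Phi^\fq\|^2=2V\nu\,C_S\,\zeta_F^{S'}(2)\|k_\tD\|^2$. The proposition now follows from \eqref{eq:plancherel}.
\end{proof}

\subsection{Removing the Adjoint Weight}

\begin{cor}\label{cor:unweighted}
Given finitely many tensors $\tD$, there are subsets $\cG(\fq)\subset\cF(\Omega,\fq)$ with $|\cG(\fq)|\sim|\cF(\Omega,\fq)|$ such that each of these tensors satisfies
\[\limsup_{q\to\infty}\frac1V\sum_{f\in\cG(\fq)}\bE|Q_\tD f|^2\le2\int_\Omega N_\tD\,d\mu.\]
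\end{cor}

\begin{proof}
Let $0<\ve<1$. Even functions with smooth compactly supported Fourier transform are dense among even Schwartz functions. So there is $h\in\cP$ with $|h|\ge1$ on $\Omega$ and $\int|h|^2N_\tD\,d\mu\le\int_\Omega N_\tD\,d\mu+\ve$ for each $\tD$. Choose $S$ as in Lemma \ref{lem:adjoint}, and let $\cG_\ve(\fq)$ be the set of $f\in\cF(\Omega,\fq)$ with $L^{S'}(1,\pi_f,\Ad)\ge1-\ve$. All terms in Proposition \ref{prop:moment} are non-negative, so
\[\limsup_{q\to\infty}\frac1V\sum_{f\in\cG_\ve(\fq)}\bE|Q_\tD f|^2\le\frac{2(1+\ve)^2}{1-\ve}\Bigl(\int_\Omega N_\tD\,d\mu+\ve\Bigr).\]
For large $q$, the set $\cG_\ve(\fq)$ has proportion at least $1-\ve$ in the family. It remains to let $\ve$ tend to $0$ sufficiently slowly as $q\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}
Write $M=M(\lambda_f)$, and put
\[P_f=\sum_j|D_jf|^2,\qquad Q_f=\sum_j(D_jf)^2.\]
The operators $D_j$ are real, so $\sum_j(D_ju_f)^2=P_f+\Re Q_f$. We also have $\bE P_f=\tr M$. Right translation by $I$ fixes $P_f$ and multiplies $Q_f$ by $\chi^2$. Since $\chi^4\ne1$, the functions $Q_f$, $P_fQ_f$ and $Q_f^2$ have mean zero. It follows that
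\begin{equation}\label{eq:variance}
\bE\Bigl(\sum_j(D_ju_f)^2-\tr M\Bigr)^2=\sum_{j,l}\bE|D_jf\cdot D_lf|^2-(\tr M)^2+\frac12\bE|Q_f|^2.
\end{equation}

We apply Corollary \ref{cor:unweighted} to two kinds of tensors.
\begin{itemize}
\item For $\tD=\frac12(D_j\otimes D_l+D_l\otimes D_j)$ we have $Q_\tD f=D_jf\cdot D_lf$ and $2N_\tD=M_{jj}M_{ll}+M_{jl}^2$.
\item For $\tD=\sum_jD_j\otimes D_j$ we have $Q_\tD f=Q_f$ and $N_\tD=\tr(M^2)$.
\end{itemize}
Sum \eqref{eq:variance} over $\cG(\fq)$ and divide by $V$. In the limit, the first term contributes at most $\int_\Omega((\tr M)^2+\tr(M^2))\,d\mu$, and the third at most $\int_\Omega\tr(M^2)\,d\mu$. The second term tends to $-\int_\Omega(\tr M)^2d\mu$, by \eqref{eq:weyl} and the boundedness of $\tr M$ on $\Omega$. Since $|\cF(\Omega,\fq)|\sim V\mu(\Omega)$, the theorem follows. \qed

\section{Gaussian Value Distribution}\label{sec:stein}

\subsection{Stein's Identity}\label{subsec:stein}
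At each real place $v$ we use the basis
\[X_{v,0}=\tfrac12\sm01{-1}0,\qquad X_{v,1}=\tfrac12\sm100{-1},\qquad X_{v,2}=\tfrac12\sm0110\]
of the Lie algebra, and we declare it orthonormal. The Casimir operator $X_{v,0}^2-X_{v,1}^2-X_{v,2}^2$ acts on $\pi_f$ by $\lambda_v$. We have $X_{v,0}e_\lambda=0$. By $K_\infty$-invariance, the $2d$ vectors $X_{v,1}e_\lambda$ and $X_{v,2}e_\lambda$ are mutually orthogonal, and
\begin{equation}\label{eq:gram}
\|X_{v,1}e_\lambda\|^2=\|X_{v,2}e_\lambda\|^2=\lambda_v/2.
\end{equation}

Let $0<\ve<1$. By \eqref{eq:weyl} we may cut $\Omega$ into finitely many small boxes and treat each separately. We may thus assume that there are constants $w_v>0$ with
\begin{equation}\label{eq:weights}
\frac{1-\ve}d\le w_v\lambda_v\le\frac1d\qquad\text{for all }\lambda\in\Omega\text{ and all }v|\infty.
\end{equation}
Put $L_f=\sum_vw_v\lambda_v\ge1-\ve$. For a real smooth vector $u\in\pi_f$ define
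\[\Gamma(u)=\Gamma_+(u)-\Gamma_-(u),\qquad\Gamma_+(u)=\sum_vw_v\bigl((X_{v,1}u)^2+(X_{v,2}u)^2\bigr),\qquad\Gamma_-(u)=\sum_vw_v(X_{v,0}u)^2.\]
The vector fields preserve the measure on the compact space $[G]$. For $\phi\in C^1(\bR)$, integration by parts therefore gives
\begin{equation}\label{eq:stein}
L_f\,\bE[u\phi(u)]=\bE[\Gamma(u)\phi'(u)].
\end{equation}
In particular $\bE\Gamma(u)=L_f\bE u^2$.

\subsection{Proof of Theorem \ref{thmA}}
Let $b:\bR\to[0,1]$ be continuous. By Stein's lemma \cite{Stein}, the equation $\phi'(x)-x\phi(x)=b(x)-\bE b(Z)$ has a $C^1$ solution with $|\phi'|\le2$. We insert it into \eqref{eq:stein} with $u=u_f$, and note that $\Gamma_-(u_f)=0$. Taking the supremum over $b$ gives the following weighted form of Meckes' inequality \eqref{eq:meckes}:
\begin{equation}\label{eq:TV}
\dTV(u_f,Z)\le\frac2{L_f}\,\bE|\Gamma_+(u_f)-L_f|.
\end{equation}

Apply Theorem \ref{thmC} to the $2d$ operators $\sqrt{w_v}X_{v,1}$ and $\sqrt{w_v}X_{v,2}$. By \eqref{eq:gram} the Gram matrix is diagonal, and each entry $w_v\lambda_v/2$ occurs twice. Hence
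\[\tr M(\lambda_f)=L_f,\qquad2\tr\bigl(M(\lambda)^2\bigr)=\sum_v(w_v\lambda_v)^2\le\frac1d.\]
We use \eqref{eq:TV} and the Cauchy--Schwarz inequality on $\cG(\fq)$, and the bound $\dTV\le1$ on its complement. This gives
\[\limsup_{q\to\infty}\frac1{|\cF(\Omega,\fq)|}\sum_{f\in\cF(\Omega,\fq)}\dTV(u_f,Z)\le\frac2{(1-\ve)\sqrt d}.\]
The same bound follows for the original box, and we let $\ve\to0$. \qed

\subsection{Proof of Theorem \ref{thmB}}
We keep the reduction \eqref{eq:weights}. Write $z_j=x_jo$ with $x_j\in G_\infty^+$. Put $D=\sum_ja_jR(x_j)$ and $u=Du_f$, and let $\|a\|_1=\sum_j|a_j|$. Then $u(g)=\sum_ja_ju_f(gz_j)$, and its variance is
\[s_f:=\bE u^2=\|De_{\lambda_f}\|^2=\sum_{j,l}a_ja_l\,\Xi_{\lambda_f}(z_j,z_l).\]
Taking $\phi(x)=e^{itx}$ in \eqref{eq:stein}, we find
\[\frac d{dt}\Bigl(e^{s_ft^2/2}\,\bE e^{itu}\Bigr)=te^{s_ft^2/2}\,\bE\Bigl[\Bigl(s_f-\frac{\Gamma(u)}{L_f}\Bigr)e^{itu}\Bigr].\]
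Integration over $0\le t\le1$ gives
\begin{equation}\label{eq:char}
\bigl|\bE e^{iu}-e^{-s_f/2}\bigr|\le\frac1{2L_f}\,\bE|\Gamma(u)-\bE\Gamma(u)|\le\frac1{2(1-\ve)}\sum_\pm\bE|\Gamma_\pm(u)-\bE\Gamma_\pm(u)|.
\end{equation}

Each of $\Gamma_\pm(u)$ is a sum of squares of the kind treated in Theorem \ref{thmC}, formed with operators $\sqrt{w_v}X_{v,l}D$. Let $M_+$ and $M_-$ be the corresponding Gram matrices, of sizes $2d$ and $d$. To bound them, let $Y_v$ be arbitrary elements of the Lie algebras at the real places. Then
\[\sum_v\sqrt{w_v}\,Y_vDe_\lambda=\sum_ja_jx_j\sum_v\sqrt{w_v}\,\bigl(\Ad(x_j^{-1})Y_v\bigr)e_\lambda.\]
At each place, $\Ad(x_j^{-1})$ has operator norm at most $e^\rho$. For fixed $j$ the vectors in the inner sum are orthogonal. By \eqref{eq:gram} and \eqref{eq:weights},
\[\Bigl\|\sum_v\sqrt{w_v}\,Y_vDe_\lambda\Bigr\|^2\le\beta\sum_v\|Y_v\|^2,\qquad\beta:=\frac{e^{2\rho}\|a\|_1^2}{2d}.\]
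So all eigenvalues of $M_\pm$ lie in $[0,\beta]$. This gives $2\tr(M_+^2)\le4d\beta^2$ and $2\tr(M_-^2)\le2d\beta^2$.

We now apply Theorem \ref{thmC} and the Cauchy--Schwarz inequality to both terms in \eqref{eq:char}. On the negligible set of excluded forms we bound the left side of \eqref{eq:char} by $2$. The upper limit in Theorem \ref{thmB} is therefore at most
\[\frac{(2+\sqrt2)\sqrt d\,\beta}{2(1-\ve)}=\frac{2+\sqrt2}{4(1-\ve)}\cdot\frac{e^{2\rho}\|a\|_1^2}{\sqrt d}.\]
The first factor is less than $1$ for small $\ve$, and the theorem follows. \qed

\end{document}
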